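\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\Tk}{\mathcal T}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[An aperiodic rep-tile]{A connected rep-tile which tiles only non-periodically}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A rep-tile is a tile which can be cut into congruent pieces similar to itself. It is an old question whether every rep-tile admits a periodic tiling. We show that the answer is negative in every dimension $d\ge4$, even for connected tiles. In $\R^4$, no tiling by congruent copies of our tile has a translational symmetry. The tile is defined by a set of digits, and its tiling property and connectedness are read from the graph of potential overlaps of Akiyama and Lee.
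\end{abstract}

\maketitle

{\footnotesize Keywords: Rep-tiles, Aperiodic tiles, Self-similar tilings, Potential overlaps, Coincidence, Matching rules.}

\section{Introduction}

Rep-tiles, introduced by Golomb \cite{Gol}, are the simplest source of hierarchical tilings. Repeated inflation and subdivision of a rep-tile produces a tiling of the whole space, and for the chair or the sphinx this tiling is non-periodic. However, these tiles can also be arranged periodically. Gardner \cite[Ch.\,5]{Gar} observed that the same holds for all known plane rep-tiles, and recorded as an open problem whether there is a rep-tile which does not tile periodically. The question makes sense in every dimension, and for the rep-tiles with fractal boundary studied since the work of Bandt \cite{Ban}, Gelbrich \cite{Gel} and Vince \cite{Vin}. The aim of this paper is to construct such a rep-tile.

Earlier results on rep-tiles point in the opposite direction. The constructions in \cite{Ban,Gel} start from a lattice or a crystallographic group. For pieces which are translates of each other, Lagarias and Wang conjectured that every integral self-affine tile tiles periodically \cite{LW1}, and proved this for standard digit sets \cite{LW2}. Recently An and He \cite{AH} proved it for all integral self-affine tiles in the plane.

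On the other hand, several single tiles which tile only non-periodically are now known. These include the hexagonal tile of Socolar and Taylor \cite{ST}, the hat \cite{SMKG}, the translational tile of Greenfeld and Tao \cite{GT} in high dimension, its connected version \cite{GK}, and a translational tile in dimension three \cite{OAI}. None of them is known to be a rep-tile. The hierarchies of \cite{ST,SMKG} are described with several shapes or labels. The general theorems of Mozes \cite{Moz} and Goodman-Strauss \cite{GS} enforce a substitution by adding many decorated tiles. To our knowledge no aperiodic rep-tile was known in any dimension.

There are two difficulties. First, we need an aperiodic local rule and a substitution preserving it in which all tiles are congruent, so that a tile is subdivided in one way regardless of its neighbours. We obtain these by separating two rules modelled on those of \cite{ST}. Each rule alone has such a substitution, but the two live at different scales. Placing them in two orthogonal planes, in both orders, gives a single congruence class in $\R^4$.

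Second, the rule has to be enforced by the shape. The usual bumps and dents destroy the rep-tile property, unless every bump is made of small copies of the tile, which have bumps in turn. The shape is then a fractal whose intersections are hard to test. Akiyama and Lee \cite{AL} met this obstacle when computing the overlap coincidence of Solomyak \cite{Sol}. They replaced intersecting pairs of tiles by pairs at bounded distance, called potential overlaps, and recognized those without common interior by counting paths with multiplicities. We use their idea as a tool of design. We choose the digits so that a pair in a legal configuration has too few descendants to overlap, while every nearby pair has an infinite path and therefore touches. The first property makes the attractor a rep-tile, and the second makes it connected.

Our result does not cover dimensions two and three. In particular, Gardner's question for plane figures remains open. We do not claim that the tile is a polyhedron or a topological ball.

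In Section \ref{sec:pre} we fix notation and state the main theorem. Section \ref{sec:legal} describes the local rule and its substitution, and Section \ref{sec:digits} constructs the digits. In Section \ref{sec:over} we count potential overlaps and obtain a connected rep-tile. In Section \ref{sec:rigid} we determine all its tilings. Section \ref{sec:ex} contains examples.

\section{Preliminary}\label{sec:pre}

\subsection{Tilings and rep-tiles}

A \emph{tile} is a non-empty compact subset of $\R^d$ which is the closure of its interior. A \emph{tiling by $T$} is a family of images of $T$ under arbitrary isometries which cover $\R^d$ and have pairwise disjoint interiors. Such a family is locally finite, and each member misses the interior of every other one. A \emph{period} of a tiling is a vector whose translation preserves it. The tiling is \emph{periodic} if its periods span $\R^d$. A tile $T$ is a \emph{rep-tile} if, for some $c>1$, the set $cT$ is a finite union of congruent copies of $T$ with disjoint interiors. We write $B_t(z)$ for the closed ball of radius $t$ about $z$, and $B_t=B_t(0)$.

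\subsection{Cells and digits}

Fix $d\ge4$ and write $\R^d=\C\times\C\times\R^{d-4}$. Let $\omega=e^{2\pi i/3}$ and $\OO=\Z[\omega]$, and let $\mu$ be the group of sixth roots of unity. The lattice $L=\OO\times\OO\times\Z^{d-4}$ has covolume $3/4$, and every point of $\R^d$ is within $\sqrt d$ of $L$. For $u_1,u_2\in\mu$ put
\[
[u_1,u_2](z_1,z_2,t)=(u_1z_1,u_2z_2,t),\qquad \tau(z_1,z_2,t)=(z_2,z_1,t).
\]
Let $H$ be the group of all $[u_1,u_2]$, and let $G=H\cup H\tau$, a group of $72$ rotations. Let $\Gamma$ be the group of isometries $(x,g):z\mapsto x+gz$ with $x\in L$ and $g\in G$. The \emph{position} of $\gamma=(x,g)$ is $\pos\gamma=x$. A \emph{cell} is a coset $\gamma H$, so there are two cells at each position. A \emph{configuration} is a subset of $\Gamma$ with exactly one element in each cell.

The map $\gamma=(x,g)\mapsto\gamma^{(n)}=(2^nx,g)$ is an endomorphism of $\Gamma$. Given $n\ge1$ and a finite non-empty set $D\subset\Gamma$ of \emph{digits}, there is a unique non-empty compact set $T$ with
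\begin{equation}\label{tile}
2^nT=\bigcup_{\delta\in D}\delta T
\end{equation}
by \cite{Hut}. We call the elements $\lambda^{(n)}\delta$, $\delta\in D$, the \emph{children} of $\lambda\in\Gamma$. By \eqref{tile}, the set $2^n\lambda T$ is the union of the sets $\nu T$ over the children $\nu$ of $\lambda$.

\subsection{Potential overlaps}

The following notions are adapted from \cite{AL}. Suppose that $T\subset B_r$. A pair $(\lambda,\lambda')\in\Gamma^2$ is a \emph{potential overlap} if $|\pos\lambda-\pos\lambda'|\le2r$, and a \emph{coincidence} if $\lambda=\lambda'$. For each $(\delta,\delta')\in D^2$ we draw an edge
\[
(\lambda,\lambda')\longrightarrow(\lambda^{(n)}\delta,\lambda'^{(n)}\delta')
\]
whenever both pairs are potential overlaps. Modulo $\Gamma$ this is a finite graph with multiple edges. Let $K_k(\lambda,\lambda')$ be the number of paths of length $k$ starting at $(\lambda,\lambda')$.

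\begin{lem}\label{cover}
The set $\lambda T\cap\lambda'T$ is covered by $K_k(\lambda,\lambda')$ balls of radius $2^{-nk}r$.
\end{lem}

\begin{proof}
If $z\in\lambda T\cap\lambda'T$, there are children $\nu$ of $\lambda$ and $\nu'$ of $\lambda'$ with $2^nz\in\nu T\cap\nu'T$. Both pairs are potential overlaps. Repeating this, we get a path of length $k$ whose last pair $(\nu,\nu')$ satisfies $2^{nk}z\in B_r(\pos\nu)$.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{main}
Let $d\ge4$. For every sufficiently large $n$ there is a set $D\subset\Gamma$ of $2^{nd}$ digits such that the solution $T$ of \eqref{tile} has the following properties.
\begin{itemize}
\item[(i)] $T$ is a connected rep-tile, and it tiles $\R^d$.
\item[(ii)] The periods of every tiling by $T$ form a group of rank $d-4$. In particular, no tiling by $T$ is periodic.
\item[(iii)] If $d=4$, the symmetry group of every tiling by $T$ has at most $72$ elements.
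\end{itemize}
\end{thm}

The construction is summarized as follows.

\noindent\hrulefill
\begin{enumerate}
\item Define a class of non-periodic \emph{legal} configurations, and a substitution $\Phi$ which preserves it.
\item Find the \emph{background}, the part of $\Phi^n\Lambda$ which is the same for all legal $\Lambda$.
\item Give the elements of the background new parents, so that the children of each element approximate a prescribed connected set with protruding threads.
\item Count potential overlaps to show that legal configurations give tilings.
\item Use the threads to show that there are no other tilings.
\end{enumerate}
\vspace{-2mm}
\noindent\hrulefill

\section{Legal configurations}\label{sec:legal}

\subsection{Hexagonal patterns}

A bar denotes reduction from $\OO$ to $\OO/2\OO=\F_4=\{0,1,\omega,\omega^2\}$, not complex conjugation. Note that $\sqrt{-3}=1+2\omega$ reduces to $1$. Define $s:\mu\to\{\pm1\}$ by
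\[
s(1)=s(\omega)=s(-\omega)=1,\qquad s(-1)=s(\omega^2)=s(-\omega^2)=-1 .
\]

\begin{defi}
For $\kappa\in\{1,\sqrt{-3}\}$, a \emph{$\kappa$-pattern} is a function $u:\OO\to\mu$ with
\begin{equation}\label{rule}
s\big(\eps/u(x)\big)=-s\big(-\eps/u(x+\kappa\eps)\big)\qquad(x\in\OO,\ \eps\in\mu).
\end{equation}
A \emph{matched pair} $(u,u')$ consists of a $1$-pattern $u$ and a $\sqrt{-3}$-pattern $u'$ with $\bar u=\bar u'$.
\end{defi}

The two kinds of pattern are modelled on the two matching rules of Socolar and Taylor \cite{ST}. Proposition \ref{aper} below is a version of their theorem; see \cite{LM} for the $2$-adic description. We give a proof since our formulation is different.

Along a line $x+\Z\kappa\eps$, call $s(\eps/u(x))$ the \emph{outgoing sign} at $x$ and $-s(-\eps/u(x))$ the \emph{incoming sign}. Rule \eqref{rule} says that the two ends of each step give it the same sign. The equation for $-\eps$ is the equation for $\eps$ read from the other end. The signs are
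\begin{equation}\label{table}
\begin{array}{c|cccc}
\eps/u(x)&1&-1&\pm\omega&\pm\omega^2\\ \hline
\text{incoming}&+&-&-&+\\
\text{outgoing}&+&-&+&-
\end{array}
\end{equation}
The six outgoing signs at $x$ determine $u(x)$.

Put $V=\mu\cup\sqrt{-3}\,\mu$. We call $\alpha:\OO\to\F_4^\times$ \emph{alternating} if on every line $x+\Z v$ with $v\in V$ the two values different from $\bar v$ occur alternately, once the occurrences of $\bar v$ are deleted.

\begin{lem}\label{exist}
The alternating functions are exactly the functions $\bar u$ with $(u,u')$ a matched pair. Such functions exist.
\end{lem}

\begin{proof}
By \eqref{table}, $\bar u$ is alternating for every matched pair. Conversely, let $\alpha$ be alternating and fix $\kappa$. For $\eps\in\{1,\omega,\omega^2\}$ we can put signs on the steps of each line $x+\Z\kappa\eps$ so that the sign is kept at points with $\alpha=\bar\eps$ and changes as in \eqref{table} at the other points. At $x$, take the $\eps$ with $\bar\eps=\alpha(x)$, and put $u(x)=\pm\eps$ according to the sign of the two adjacent steps. This is a $\kappa$-pattern with $\bar u=\alpha$.

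For existence, put $\alpha(0)=1$ and $\alpha(2^ky)=\bar y$ for $y\notin2\OO$. Consider a line $x+\Z v$. If it contains $0$, all its other points have the value $\bar v$. If it misses $2\OO$, the two values different from $\bar v$ alternate on it. Otherwise we may take $x\in2\OO$. Then every second point has the value $\bar v$, and the remaining values are those on $x/2+\Z v$. This reduction halves the distance from $0$ to the real line $x+\R v$. That distance is positive, since $v$ is primitive, and it takes a discrete set of values. So the reduction terminates.
\end{proof}

\begin{prop}\label{aper}
An alternating function has no non-zero period.
\end{prop}

\begin{proof}
Alternation implies
\begin{equation}\label{weak}
\alpha(x)\ne\bar v\quad\Longrightarrow\quad\alpha(x\pm v)\ne\alpha(x)\qquad(v\in V).
\end{equation}
The three sides of a unit triangle of $\OO$ have three different residues. Call the triangle \emph{good} if the value at each vertex is the residue of the opposite side.

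We first find a good triangle. The value at a point equals the residue of exactly two of its six edges, and there are three edges per point. Counting in a large disc, we find an edge $xy$ whose residue is neither $\alpha(x)$ nor $\alpha(y)$. By \eqref{weak}, $\alpha(x)\neq\alpha(y)$. In one of the two triangles $xyz$ on this edge, $\alpha(x)$ is the residue of $yz$, and then $\alpha(y)$ is the residue of $xz$. By \eqref{weak}, $\alpha(z)$ differs from $\alpha(x)$ and $\alpha(y)$. So $xyz$ is good.

Next let $\{x,x+\eps,x+\eps'\}$ be good, so that its values are $\bar\eps+\bar\eps'$, $\bar\eps'$ and $\bar\eps$ in this order. Apply \eqref{weak} at $x$ with $v=\eps$, and at $x+\eps'$ with $v=\eps+\eps'\in\sqrt{-3}\,\mu$. We obtain $\alpha(x-\eps)=\bar\eps'$. Likewise $\alpha(x-\eps')=\bar\eps$. Hence the point reflection of a good triangle in one of its vertices is good.

Two successive reflections give the translation by twice any side, so all translates of a good triangle by $2\OO$ are good. Let $c+2\OO$ be the coset containing none of its vertices. Since the elements of $\F_4$ add up to $0$, we get
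\[
\alpha(x)=\overline{x-c}\qquad\text{for all }x\notin c+2\OO .
\]
Only one coset has this property, so every period $p$ lies in $2\OO$. The points $c+2y+v$ have the value $\bar v$. Hence $y\mapsto\alpha(c+2y)$ is again alternating, and it has the period $p/2$. By induction $p\in2^k\OO$ for all $k$, so $p=0$.
\end{proof}

\subsection{Links}

\begin{defi}
A configuration is \emph{legal} if, for two matched pairs $(u_1,u_1')$ and $(u_2,u_2')$, it consists of the elements
\begin{equation}\label{legal}
\big(x,[u_1(x_1),u_2'(x_2)]\big),\qquad\big(x,[u_1'(x_1),u_2(x_2)]\tau\big)\qquad(x=(x_1,x_2,t)\in L).
\end{equation}
\end{defi}

If $\Lambda$ is legal, then so is $\gamma\Lambda$ for every $\gamma\in\Gamma$. Indeed, translations and elements of $H$ translate and rotate the patterns, and $\tau$ exchanges the two matched pairs. In particular, some legal configuration contains the identity.

We express legality by finitely many \emph{links} $(A,A')$, where $A\subset H$ and $A'$ is contained in one cell different from $H$. Below, braces denote the set of $[w_1,w_2]\in H$ satisfying the condition, and $t_x$ is the translation by $x$.
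\[
\begin{array}{lll}
\text{(L1)}&A=\{w_1=\pm1\},&A'=A\tau;\\
\text{(L2)}&A=\{w_2=1\},&A'=t_{(1,0,0)}A;\\
\text{(L3)}&A=\{w_1=1\},&A'=t_{(0,1,0)}A;\\
\text{(L4)}&A=\{w_1=w_2=1\},&A'=t_{(0,0,e)}A;\\
\text{(L5)}&A=\{s(1/w_1)=\varsigma\},&A'=t_{(1,0,0)}\{s(-1/w_1)=-\varsigma\};\\
\text{(L6)}&A=\{s(1/w_2)=\varsigma\},&A'=t_{(0,\sqrt{-3},0)}\{s(-1/w_2)=-\varsigma\}.
\end{array}
\]
Here $\varsigma$ runs over $\pm1$, and $e$ over the unit vectors of $\Z^{d-4}$.

\begin{lem}\label{links}
\begin{itemize}
\item[(i)] A legal configuration meets $\gamma A$ if and only if it meets $\gamma A'$, for every link and every $\gamma\in\Gamma$.
\item[(ii)] Let $\Lambda\subset\Gamma$ be non-empty with at most one element in each cell. Suppose that $\Lambda$ meets $\gamma A'$ whenever it meets $\gamma A$, for every link and every $\gamma\in\Gamma$. Then $\Lambda$ is legal.
\end{itemize}
\end{lem}

\begin{proof}
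(i) By invariance we may take $\gamma=1$. The claim then follows from \eqref{legal} and \eqref{rule}.

(ii) Let $\lambda=(x,[w_1,w_2])\in\Lambda$ and $\eps\in\mu$. Use (L1)--(L4) with $\gamma$ equal to $(x,[w_1,1])$, $(x,[\eps,w_2])$, $(x,[w_1,\eps])$ and $\lambda$ respectively. We find in $\Lambda$ elements of the forms
\begin{gather*}
(x,[\pm w_1,*]\tau),\qquad(x+(\eps,0,0),[*,w_2]),\\
(x+(0,\eps,0),[w_1,*]),\qquad(x+(0,0,e),[w_1,w_2]).
\end{gather*}
The hypothesis also holds for $\tau\Lambda$, which gives the corresponding statements for the other cells. Hence $\Lambda$ meets every cell, and it has the form \eqref{legal} with functions satisfying $\bar u_j=\bar u_j'$.

The links (L5) with $\gamma=(x,[\eps,1])$ give \eqref{rule} for $u_1$ with $\kappa=1$. The links (L6) with $\gamma=(x,[1,\eps])$ give it for $u_2'$ with $\kappa=\sqrt{-3}$. The same argument for $\tau\Lambda$ treats $u_2$ and $u_1'$.
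\end{proof}

\subsection{The substitution}

For a $\kappa$-pattern $u$ define $\sigma u$ by
\begin{equation}\label{sigma}
\sigma u(2x)=u(x),\qquad\sigma u(2x+\kappa\eps)=s\big(\eps/u(x)\big)\,\eps .
\end{equation}
A point $y\notin2\OO$ has exactly two representations $y=2x+\kappa\eps=2(x+\kappa\eps)-\kappa\eps$. By \eqref{rule} they give the same value, and the factor $s$ is $+1$ for exactly one of them. Moreover $\overline{\sigma u}(y)=\bar y$.

The function $\sigma u$ is a $\kappa$-pattern. On the step from $2x$ to $2x+\kappa\eps$, both ends give the sign $s(\eps/u(x))$. On a step in the direction $\eps$ between two points outside $2\OO$, the ends carry the two residues different from $\bar\eps$, and \eqref{table} gives \eqref{rule}. Also $\sigma$ takes matched pairs to matched pairs.

Let $E_\kappa=\{(0,1)\}\cup\{(\kappa\eps,\eps):s(\eps)=1\}$, and define a set of $2^d$ digits by
\[
D_1=\big\{\big((y_1,y_2,t),[w_1,w_2]\big):(y_1,w_1)\in E_1,\ (y_2,w_2)\in E_{\sqrt{-3}},\ t\in\{0,1\}^{d-4}\big\}.
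\]
Put $\Phi\Lambda=\{\lambda^{(1)}\delta:\lambda\in\Lambda,\ \delta\in D_1\}$ and $D_n=\Phi^n\{1\}$. Then $\pos D_n\subset B_{2^n\sqrt d}$ and $\Phi^n(\gamma\Lambda)=\gamma^{(n)}\Phi^n\Lambda$.

\begin{lem}\label{subst}
If $\Lambda$ is legal, then $\Phi^n\Lambda$ is the legal configuration obtained by applying $\sigma^n$ to the four patterns. Each of its elements is uniquely $\lambda^{(n)}\delta$ with $\lambda\in\Lambda$ and $\delta\in D_n$.
\end{lem}

\begin{proof}
It suffices to take $n=1$. By the remarks after \eqref{sigma}, the pairs $(2x+u(x)y,\,u(x)w)$ with $x\in\OO$ and $(y,w)\in E_\kappa$ list the graph of $\sigma u$ without repetition. This proves the claim for the elements of the first kind in \eqref{legal}. For those of the second kind, $\tau$ exchanges the two factors of $D_1$. So $E_{\sqrt{-3}}$ acts on $u_1'$ and $E_1$ acts on $u_2$, as required.
\end{proof}

\section{Choosing the digits}\label{sec:digits}

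\subsection{The background}

Let $W$ be the set of $(z_1,z_2,t)\in\R^d$ such that $z_1$ or $z_2$ lies on a line $x+\R v$ with $x\in\OO$ and $v\in V$. It is a $\Gamma$-invariant locally finite union of hyperplanes.

\begin{lem}\label{back}
If $y\in L$ and $2^{-n}y\notin W$, then the two elements of $\Phi^n\Lambda$ with position $y$ do not depend on the legal configuration $\Lambda$.
\end{lem}

\begin{proof}
Since the outgoing signs determine the value of a pattern, it is enough to prove the following. If a line $x+\Z\kappa\eps$ misses $2^n\OO$, then the signs of $\sigma^nu$ along it do not depend on the $\kappa$-pattern $u$.

For $n=0$ there is no such line. Let $n\ge1$. If the line misses $2\OO$, then $\sigma^nu$ has the residue $\bar x'\ne\bar\eps$ at each of its points $x'$, and \eqref{table} determines the signs. Otherwise take $x\in2\OO$. By \eqref{sigma}, the signs are those of $\sigma^{n-1}u$ along $x/2+\Z\kappa\eps$, each repeated twice. This line misses $2^{n-1}\OO$, and we conclude by induction.
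\end{proof}

\subsection{The skeleton}

Let $\ell$ be a large constant depending only on $d$. It is fixed in Lemmas \ref{net} and \ref{haus}. Put $\rho=4\ell$ and $r=2\rho$, and take an integer
\begin{equation}\label{M}
M\ge\tfrac83(d+1)\Vol(B_{2r+2}).
\end{equation}
Let $S$ be the union of the spheres $\partial B_{\sqrt d+1}$ and $\partial B_\rho$ and of the $H$-images of one radius of $B_\rho$. Put $Z_0=B_{\sqrt d+1}\cup S$. This set is connected and $H$-invariant.

To each link we attach $M$ indices. Let $I$ be the set of all indices, and write $(A_i,A_i')$ for the link of $i\in I$. Choose points $p_i$ in the open unit ball with the following properties.
\begin{itemize}
\item[(P1)] The points $\gamma p_i$, for $\gamma\in\Gamma$ and $i\in I$, are pairwise distinct and lie outside $W\cup S$.
\item[(P2)] Any $d+1$ of the $p_i$ are affinely independent.
\item[(P3)] If $i\ne j$, $b\in A_k'$, $b'\in A_l'$ and $|b^{-1}p_k-b'^{-1}p_l|=|p_i-p_j|$, then $\{k,l\}=\{i,j\}$ and $b=b'$.
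\end{itemize}
Almost every choice works. For (P3), the squared equation is polynomial in the points. If it holds identically, then the same variables occur on both sides, and $bb'^{-1}$ is the identity.

Fix $\eta\in(0,1/4)$ so small that, with $U_i=B_\eta(p_i)$, the balls $\gamma U_i$ are pairwise disjoint and miss $W\cup S$. In each $U_i$ choose a radius $J_i$, that is, a closed segment from $p_i$ to $\partial U_i$. We require that for each link the directions of its $M$ radii span $\R^d$. Define
\[
Z_1=Z_0\setminus\bigcup_{\gamma\in\Gamma,\ i\in I}\gamma U_i^\circ,\qquad
Z=Z_1\cup\bigcup_{h\in H,\ i\in I}hU_i\cup\bigcup_{i\in I,\ b\in A_i'}b^{-1}J_i .
\]
Every ball $\gamma U_i$ which meets $Z_0$ lies in the interior of $B_{\sqrt d+1}$. This applies to $hU_i$, and also to $b^{-1}U_i$ because $|b^{-1}p_i|<1+\sqrt3$. So the \emph{skeleton} $Z$ is obtained from $Z_0$ by making finitely many round cavities and inserting a radius in some of them. It is compact and connected.

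Call $z\in Z$ an \emph{end} if some neighbourhood of $z$ in $Z$ is contained in a ray issuing from $z$. The ends are exactly the points $b^{-1}p_i$ with $b\in A_i'$. None of the objects chosen so far depends on $n$.

\begin{lem}\label{net}
Let $\ell$ be large in terms of $d$. For all large $n$ there is a finite set $Y\subset L$ such that
\begin{itemize}
\item[(i)] $2^{-n}Y$ misses $W$ and all the balls $\gamma U_i$;
\item[(ii)] the sets $\gamma^{(n)}Y$, $\gamma\in\Gamma$, are pairwise disjoint;
\item[(iii)] the Hausdorff distance between $Y$ and $2^nZ_1$ is at most $2\ell$.
\end{itemize}
\end{lem}

\begin{proof}
The constants in this proof depend only on $d$. Take a maximal $\ell$-separated subset $X$ of $2^nZ_1$. For each $x\in X$ in turn we choose one point of $L\cap B_\ell(x)$. This ensures (iii).

For large $n$, the ball $B_\ell(x)$ meets at most one of the balls $2^n\gamma U_i$, and $x$ is not interior to it. By convexity, an open half of $B_\ell(x)$ misses all of them. This half contains at least $c\ell^d$ points of $L$.

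We discard the points of $2^nW$ and the points fixed by some $\gamma^{(n)}\ne1$. Within $B_\ell(x)$ they lie on boundedly many hyperplanes, so there are $O(\ell^{d-1})$ of them.

We also discard the points $\gamma^{(n)}y'$, where $y'$ was chosen for an earlier $x'\in X$. If such a point lies in $B_\ell(x)$, then $\gamma Z_0$ comes within distance $1$ of $2^{-n}x$. A neighbourhood of $Z_0$ of bounded width has volume $O(\rho^{d-1})$, so there are $O(\ell^{d-1})$ such $\gamma$. For each of them there are at most $5^d$ possible $x'$, since $X$ is $\ell$-separated.

For large $\ell$ some point remains, and we choose it. The resulting set satisfies (i) and (ii).
\end{proof}

\subsection{The digit set}

Let $n$ be large and let $\Lambda$ be legal. For $i\in I$, let $\Theta_i$ be the set of elements of $\Phi^n\Lambda$ with position in $2^nU_i$. The \emph{thread} $\Theta_i'\subset\Theta_i$ consists of those with position within $\sqrt d$ of $2^nJ_i$. Let $\Theta_0$ be the set of elements of $\Phi^n\Lambda$ with position in $Y$, and put $\Theta_0'=\emptyset$.

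By Lemma \ref{back}, these sets do not depend on $\Lambda$. Applying this to $\gamma^{-1}\Lambda$, we see that $\gamma^{(n)}\Theta_i$ is the set of all elements of $\Phi^n\Lambda$ with position in $2^n\gamma U_i$, or in $\gamma^{(n)}Y$ if $i=0$. The sets $\gamma^{(n)}\Theta_i$, for $\gamma\in\Gamma$ and $i\in I\cup\{0\}$, are pairwise disjoint. Let $N$ be their union. We define
\begin{equation}\label{D}
\begin{split}
D=(D_n\setminus N)\ &\cup\bigcup_{i\in I\cup\{0\}}\ \bigcup_{h\in H}h(\Theta_i\setminus\Theta_i')\\
&\cup\bigcup_{i\in I}\ \bigcup_{h\in H\setminus A_i}h^{-1}\Theta_i'\ \cup\ \bigcup_{i\in I}\ \bigcup_{b\in A_i'}(b^{-1})^{(n)}\Theta_i' .
\end{split}
\end{equation}
From now on, children refer to this digit set.

\begin{prop}\label{exact}
For every legal $\Lambda$, the elements $\lambda^{(n)}\delta$ with $\lambda\in\Lambda$ and $\delta\in D$ list $\Phi^n\Lambda$ without repetition. Moreover $\#D=2^{nd}$.
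\end{prop}

\begin{proof}
The set $N$ is invariant under all $\gamma^{(n)}$. So by Lemma \ref{subst}, the digits in $D_n\setminus N$ produce each element of $\Phi^n\Lambda\setminus N$ exactly once, and nothing else. The other digits produce only elements of $N$.

An element of $N$ is uniquely $\gamma^{(n)}\theta$ with $\gamma\in\Gamma$ and $\theta\in\Theta_i$ for some $i$. If $\theta\notin\Theta_i'$, it is a child of $\lambda$ exactly when $\lambda\in\gamma H$. There is one such $\lambda$ in $\Lambda$. If $\theta\in\Theta_i'$, it is a child of $\lambda$ exactly when
\[
\lambda\in\gamma(H\setminus A_i)\cup\gamma A_i' .
\]
By Lemma \ref{links}(i) there is again exactly one such $\lambda$. In both cases $\lambda$ determines the digit.

Finally, $\Lambda$ and $\Phi^n\Lambda$ have the same density, which gives $\#D=2^{nd}$.
\end{proof}

\begin{lem}\label{haus}
Let $\ell$ be large in terms of $d$. For all large $n$, the Hausdorff distance between $\pos D$ and $2^nZ$ is at most $2\ell$.
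\end{lem}

\begin{proof}
The digits in $D_n\setminus N$ have positions in $2^nZ_1$. Those in $h\Theta_0$ are within $2\ell$ of $2^nZ_1$, since $Z_1$ is $H$-invariant. Those in $h\Theta_i$ with $i\in I$ lie in $2^nhU_i$. The remaining ones are within $\sqrt d$ of a segment $2^nb^{-1}J_i$.

Conversely, every point of $2^nZ_1$ is within $2\ell$ of $Y\subset\pos D$. If $z\in2^nhU_i$, then $B_{2\ell}(z)\cap2^nhU_i$ contains a ball of radius $\ell$. That ball has at least $c\ell^d$ lattice points, and only $O(\ell)$ of them belong to the thread. Finally, every point of $2^nJ_i$ is within $2\sqrt d$ of $\pos\Theta_i'$.
\end{proof}

Let $T=T_n$ be the solution of \eqref{tile} for the digit set \eqref{D}. By Lemma \ref{haus}, the maps $2^{-n}\delta$ send $B_r$ into itself. Therefore
\begin{equation}\label{limit}
T_n\subset B_r,\qquad T_n\to Z\ \text{ in the Hausdorff metric as }n\to\infty .
\end{equation}

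\section{The potential overlaps that only touch}\label{sec:over}

We now prove part (i) of Theorem \ref{main}. Put $q=2^{nd}$, the factor by which the inflation multiplies volume. As in \cite[\S4]{AL}, the point is to compare $q$ with the growth of the number of paths.

\begin{lem}\label{count}
There is a constant $C$ such that $K_k(\lambda,\lambda')\le C(q-1)^k$ for all $k$, whenever $\lambda\ne\lambda'$ belong to a common legal configuration.
\end{lem}

\begin{proof}
Fix $i\in I$. For large $n$ there is a digit $\delta_*\in\Theta_i$ whose position is farther than $2r$ from the thread and from the boundary of $2^nU_i$. Let $\Lambda$ be legal and $\lambda\in\Lambda$. Every element of $\Phi^n\Lambda$ with position within $2r$ of that of $\lambda^{(n)}\delta_*$ lies in $\lambda^{(n)}(\Theta_i\setminus\Theta_i')$. So it is a child of $\lambda$.

Consider a path starting at a pair of distinct elements of $\Lambda$. By Proposition \ref{exact}, its $j$-th pair consists of distinct elements of $\Phi^{nj}\Lambda$, and each of them has only one parent. Hence $\delta_*$ is never used for the first member. There are thus at most $(q-1)^k$ sequences of digits for the first member.

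Given this sequence, the second member of the last pair is an element of $\Phi^{nk}\Lambda$ with position in a given ball of radius $2r$. There are at most $C$ such elements, and each determines its own sequence of digits.
\end{proof}

\begin{prop}\label{tiling}
The set $T$ is a rep-tile, its interior has volume $3/8$, and $\{\lambda T:\lambda\in\Lambda\}$ is a tiling for every legal $\Lambda$.
\end{prop}

\begin{proof}
Let $F=\bigcup_{\lambda\in\Lambda}\lambda T$, a closed set. By Proposition \ref{exact}, $2^{nk}F$ is the corresponding union for $\Phi^{nk}\Lambda$, so it comes within $r+\sqrt d$ of every point. Hence $F$ is dense, and $F=\R^d$. In particular $T$ has an interior point. Iterating \eqref{tile} covers $T$ by arbitrarily small similar copies of itself contained in $T$. So $T$ is the closure of its interior.

For distinct $\lambda,\lambda'\in\Lambda$, Lemmas \ref{cover} and \ref{count} give
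\[
\Vol(\lambda T\cap\lambda'T)\le C(q-1)^kq^{-k}\Vol(B_r)\longrightarrow0\qquad(k\to\infty).
\]
So we have a tiling. Every boundary point of a tile lies in another tile, hence $\Vol(\partial T)=0$. There are two tiles for each point of $L$, hence $\Vol(T)=3/8$.

Taking $1\in\Lambda$, we get $D\subset\Phi^n\Lambda$. So the pieces in \eqref{tile} have disjoint interiors.
\end{proof}

\begin{prop}\label{conn}
The tile $T$ is connected.
\end{prop}

\begin{proof}
Call $\lambda,\lambda'\in\Gamma$ \emph{close} if their positions are at distance at most $\rho$. Then the spheres $\lambda(\partial B_\rho)$ and $\lambda'(\partial B_\rho)$ have a common point $z$. Since $\partial B_\rho\subset Z$, Lemma \ref{haus} gives a child of $\lambda$ and a child of $\lambda'$ with positions within $2\ell$ of $2^nz$. These children are close, because $\rho=4\ell$.

So every close pair starts an infinite path of close pairs. It follows that the distance between $\lambda T$ and $\lambda'T$ is at most $2^{-nk}(\rho+2r)$ for all $k$. Thus $\lambda T\cap\lambda'T\ne\emptyset$.

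The balls $B_{2\ell}(\pos\delta)$, $\delta\in D$, cover the connected set $2^nZ$, and each of them meets it. Hence any two digits are joined by a chain of digits in which consecutive ones are close. So the intersection graph of the pieces $\delta T$ is connected. By Hata's theorem \cite{Hat}, the attractor of a finite family of contractions is connected whenever the intersection graph of its first-level pieces is connected.
\end{proof}

\section{Tilings by congruent copies}\label{sec:rigid}

It remains to show that, for large $n$, every tiling by $T_n$ comes from a legal configuration. We first locate a neighbouring tile approximately by letting $n\to\infty$, and then show that the error is zero.

For an isometry $f$ put $\|f\|=\max_{z\in B_2}|f(z)-z|$. Then $\|ff'\|\le\|f\|+\|f'\|$, and the linear part of $f$ moves unit vectors by at most $\|f\|$. Every $f\ne1$ has a power with $\|f^k\|>1$. This is clear for translations. Otherwise some power of the linear part moves a unit vector by at least $\sqrt3$.

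\begin{lem}\label{match}
Let $(A,A')$ be a link and let $\gamma\in\Gamma$. Let $g$ be an isometry such that $g^{-1}\gamma p_j$ is an end of $Z$ for $d+1$ indices $j$ of this link. Then $g\in\gamma A'$.
\end{lem}

\begin{proof}
Write $g^{-1}\gamma p_j=b_j^{-1}p_{k(j)}$ with $b_j\in A'_{k(j)}$. By (P3), any two of these indices $j,j'$ satisfy $b_j=b_{j'}$ and $\{k(j),k(j')\}=\{j,j'\}$. There are at least three indices, so $k(j)=j$. Thus $g^{-1}\gamma p_j=b^{-1}p_j$ for a single $b\in A'$. By (P2), $g=\gamma b$.
\end{proof}

\begin{lem}\label{sym}
For large $n$, the only isometry preserving $T_n$ is the identity.
\end{lem}

\begin{proof}
Otherwise, after passing to powers, infinitely many $T_n$ have a symmetry $f_n$ with $\|f_n\|>1$. By \eqref{limit}, a subsequence converges to an isometry $f\ne1$ with $fZ=Z$. This $f$ permutes the ends.

Take a link and $b\in A'$. Lemma \ref{match} with $\gamma=b^{-1}$ gives $f\in b^{-1}A'$. For (L2) this set is $\{w_2=1\}$, and for (L3) it is $\{w_1=1\}$. So $f=1$, a contradiction.
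\end{proof}

\begin{prop}\label{neigh}
The following holds for large $n$. If a tiling by $T_n$ contains $T_n$, then for every link $(A,A')$ and every $a\in A$ it contains $a^{-1}bT_n$ for some $b\in A'$.
\end{prop}

\begin{proof}
Suppose that this fails for infinitely many $n$, with tilings $\Tk_n$. We may assume that the link and $a$ are fixed. Below, $i$ runs over the $M$ indices of this link, and we pass to subsequences freely. Put
\[
x_i=a^{-1}p_i,\qquad F_i^n=2^{-n}\bigcup_{\theta\in\Theta_i'}a^{-1}\theta T_n .
\]
Then $F_i^n\to a^{-1}J_i$ in the Hausdorff metric.

\smallskip
\emph{Step 1: the holes.} Take a legal $\Lambda$ containing $1$, and consider the tiling given by $\Phi^n\Lambda$, scaled by $2^{-n}$. Fix $\eta'<\eta$. For large $n$, all its tiles meeting $B_{\eta'}(x_i)$ come from $a^{-1}\Theta_i$. By \eqref{D}, the elements of $a^{-1}\Theta_i$ which are not digits are exactly those of $a^{-1}\Theta_i'$. Hence $B_{\eta'}(x_i)\subset T_n\cup F_i^n$, and $T_n$ misses the interior of each small tile forming $F_i^n$.

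A tile $T'\ne T_n$ of $\Tk_n$ is the closure of its interior, and that interior misses $T_n$. Therefore, for large $n$,
\begin{equation}\label{hole}
T'\cap B_{\eta'}(x_i)^\circ\subset F_i^n\qquad\text{for all }T'\in\Tk_n\setminus\{T_n\}.
\end{equation}

\smallskip
\emph{Step 2: the approximate position.} Choose points $x_i^n\in F_i^n\setminus T_n$ tending to $x_i$. Each lies in a tile of $\Tk_n$ other than $T_n$. Such a tile meets $B_2$, so it is contained in $B_{2r+2}$. By Proposition \ref{tiling} there are at most $\frac83\Vol(B_{2r+2})$ such tiles. By \eqref{M}, one of them, say $g_nT_n$, contains $x_i^n$ for $d+1$ indices $i$. We may assume that these indices are fixed and that $g_n\to g$.

For these indices, \eqref{limit} and \eqref{hole} give
\[
x_i\in gZ,\qquad gZ\cap B_\eta(x_i)^\circ\subset a^{-1}J_i .
\]
So $g^{-1}x_i$ is an end of $Z$. By Lemma \ref{match}, $g=a^{-1}b$ with $b\in A'$.

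\smallskip
\emph{Step 3: the exact position.} Put $f_n=g_ng^{-1}$, so that $f_n\to1$. By our assumption $gT_n\notin\Tk_n$, so $f_n\ne1$. Since $(b^{-1})^{(n)}\Theta_i'\subset D$, we have $F_i^n\subset gT_n$ for all $M$ indices $i$. Hence $f_nF_i^n\subset g_nT_n$, and \eqref{hole} yields
\begin{equation}\label{inv}
f_nF_i^n\cap B_{7\eta/8}(x_i)^\circ\subset F_i^n .
\end{equation}

Let $k_n$ be the least $k\geq1$ with $\|f_n^k\|>\eta/4$. Then $\|f_n^k\|\le\eta/4+\|f_n\|$ for all $k\le k_n$. We may assume that $f_n^{k_n}\to f$, and then $\|f\|=\eta/4$.

Let $z\in F_i^n\cap B_{\eta/2}(x_i)$. For large $n$, the points $f_n^kz$ with $k\le k_n$ lie in $B_{7\eta/8}(x_i)^\circ$. By \eqref{inv} and induction on $k$, they all lie in $F_i^n$. In the limit, $f$ maps a non-degenerate subsegment of $a^{-1}J_i$ into $a^{-1}J_i$. So $f$ preserves the line containing $a^{-1}J_i$, for every $i$.

Since $\|f\|<1$, the linear part of $f$ cannot reverse the direction of such a line. These directions span $\R^d$, so $f$ is a translation. It is parallel to all the lines, so $f=1$. This contradicts $\|f\|=\eta/4$.
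\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $n$ large enough for all the statements above. Part (i) follows from Lemma \ref{exist} and Propositions \ref{tiling} and \ref{conn}.

Let $\Tk$ be any tiling by $T$. After applying an isometry, we may assume that $T\in\Tk$. Let $\Lambda$ be the set of all isometries $g$ with $gT\in\Tk$. By Lemma \ref{sym}, distinct elements of $\Lambda$ give distinct tiles. We apply Lemma \ref{links}(ii) to $\Lambda\cap\Gamma$, which contains $1$.

Two elements $\lambda,\lambda'$ of the same cell have all of $\lambda^{(n)}\Theta_0$ as common children, by \eqref{D}. That is, the pair leads to a coincidence. The tiles $\lambda T$ and $\lambda'T$ then share an interior point. So $\Lambda$ has at most one element in each cell.

Next suppose that $\lambda=\gamma a\in\Lambda$ with $\gamma\in\Gamma$ and $a\in A$. Proposition \ref{neigh}, applied to $\lambda^{-1}\Tk$, gives $b\in A'$ with $\gamma b=\lambda a^{-1}b\in\Lambda$.

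Hence $\Lambda\cap\Gamma$ is legal. Its tiles already cover $\R^d$, so $\Lambda=\Lambda\cap\Gamma$.

A symmetry $g$ of $\Tk$ satisfies $g\Lambda=\Lambda$, and so $g\in\Lambda\subset\Gamma$. Suppose that $g$ is the translation by $(x_1,x_2,t)$. In the notation of \eqref{legal}, $x_1$ is a period of $\bar u_1$ and $x_2$ is a period of $\bar u_2$. By Lemma \ref{exist} and Proposition \ref{aper}, $x_1=x_2=0$. Conversely, every vector of $\{0\}\times\{0\}\times\Z^{d-4}$ is a period of \eqref{legal}. This proves (ii).

If $d=4$, the symmetry group is a subgroup of $\Gamma$ with no non-trivial translation. It therefore embeds in $G$, which proves (iii).
\end{proof}

\section{Examples}\label{sec:ex}

\begin{ex}
Both kinds of pattern are needed. Put $\alpha(x)=\omega^j$ when $x\equiv j\pmod{\sqrt{-3}}$, for $j=0,1,2$. Along each line $x+\Z\eps$ the three values occur cyclically. By the construction in Lemma \ref{exist}, $\alpha$ is the residue of a $1$-pattern, and this pattern is periodic. It is not part of a matched pair, because $\alpha$ is constant on the lines $x+\Z\sqrt{-3}\,\eps$, contrary to \eqref{weak}.
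\end{ex}

\begin{ex}
We show how a broken link appears in the potential overlap graph. Let $\lambda\in\gamma(H\setminus A_i)$ and $\lambda'\in\gamma A_i'$. By \eqref{D}, every element of $\gamma^{(n)}\Theta_i'$ is a child of both. So $(\lambda,\lambda')$ leads to a coincidence in one step, and the two tiles overlap along a thread.

If instead $\lambda\in\gamma A_i$, that thread is a hole in $\lambda T$, and $\lambda'T$ fills it. When such a pair occurs in a legal configuration, it has infinite paths in the graph, but their growth rate is at most $q-1$. So the two tiles touch without overlapping.
\end{ex}

\begin{rem}
Lemmas \ref{cover} and \ref{count} also show that the upper box dimension of $\partial T$ is at most $d\log(q-1)/\log q<d$. The threshold for $n$ in Theorem \ref{main} comes from a compactness argument, and we have not estimated it. The dimension four is used in Lemma \ref{subst}, where $\tau$ makes the two kinds of element in \eqref{legal} congruent. We do not know whether an aperiodic rep-tile exists in $\R^2$ or $\R^3$.
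\end{rem}

\end{document}
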